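\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=26mm]{geometry}
\usepackage[hidelinks]{hyperref}

\makeatletter
\renewcommand{\paragraph}{%
	\@startsection{paragraph}{4}{\z@}%
	{1.5ex plus .5ex minus .2ex}{-1em}%
	{\normalfont\bfseries}}
\makeatother

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\Mov}{\overline{\operatorname{Mov}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[The movable cone of $\overline M_{0,n}$ is universal]{The movable cone of the moduli space of stable rational curves is universal}
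\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all $k$-dimensional rational linear sections of the closed cone of movable divisors on $\overline M_{0,n}$, for $n$ large in terms of $k$. They are exactly the closed pointed convex cones whose complement can be enumerated by an algorithm. In particular, every movable cone of a smooth projective variety is such a section, and for each large $n$ no algorithm decides whether a divisor on $\overline M_{0,n}$ is a limit of movable divisors. The proof realizes the cone of polynomials that are nonnegative on $\N^r$. It uses nef divisors glued along a reducible variety, whose rulings transport orders of vanishing through an infinite equivalence relation.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We work over $\C$. For a smooth projective variety $X$, let $\Mov(X)\subset N^1(X)_\R$ be the closed cone generated by the linear systems without fixed components. On a Mori Dream Space it is rational polyhedral, and its chamber decomposition lists all rational contractions. Hu-Keel~\cite{HK} raised the question of whether the birational geometry of $\overline M_{0,n}$ has such a finite description.

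The answer is now known. Castravet-Tevelev~\cite{CT} found the first values of $n$ for which it is negative, and the bound was lowered in~\cite{GK,HKL}. The pseudoeffective cone was shown to be nonpolyhedral by Castravet-Laface-Tevelev-Ugaglia~\cite{CLTU} for $n\geq10$ and by Mullane~\cite{Mul} for $n\geq8$. Braun~\cite{Bra} settled the last case $n=7$, and found a plane section of the pseudoeffective cone that touches a conic along a Cantor set. Alexeev~\cite{Ale} disproved the conjectural description of the nef cone by F-curves.

These results leave room for a description of a different kind. Braun's Cantor set, for instance, is the limit set of an explicit group generated by three reflections. One would like to know which shapes really occur, and whether some finite procedure could still list the divisors that move. We answer both questions for the closed movable cone.

A closed subset of $\R^k$ is \emph{effectively closed} if its complement is the union of a recursively enumerable set of open balls with rational centres and radii. A cone is \emph{pointed} if it contains no line. A \emph{section} of $\Mov(X)$ is its preimage under an injective linear map $\R^k\to N^1(X)_\R$ defined over $\Q$.

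\begin{maintheorem}\label{thm}
For every $k$ there is $n(k)$ with the following property. If $n\geq n(k)$, then a subset of $\R^k$ is a section of $\Mov(\overline M_{0,n})$ if and only if it is a pointed, effectively closed convex cone.
\end{maintheorem}

The condition is necessary on every smooth projective variety. Hence the movable cones of all such varieties of Picard number $k$ are sections of the movable cone of a single $\overline M_{0,n}$. So are all closed pointed convex cones in $\R^k$ that are semialgebraic over $\Q$.

The geometric content lies in the following special case. Let $\N=\{0,1,2,\ldots\}$, and let $\cN_{r,d}$ be the cone of real polynomials in $r$ variables of degree at most $d$ that are nonnegative on $\N^r$.

\begin{maintheorem}\label{thm:poly}
For all $r,d\geq1$ and all sufficiently large $n$, the cone $\cN_{r,d}$ is a section of $\Mov(\overline M_{0,n})$.
\end{maintheorem}

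It follows that, for each large $n$, membership in $\Mov(\overline M_{0,n})$ is undecidable.

The closest earlier result is the universality theorem of~\cite{CLTU}, which obtains every blowup of a projective toric variety at a general point from $\overline M_{0,n}$ by rational contractions. The toric projection in Section~\ref{sec:boundary} comes from there and from~\cite{CT}. Theorem~\ref{thm} is a Murphy's law in the sense of Vakil~\cite{Vak}, with cones in place of singularities. Koll\'ar~\cite{Kol} used gluing along an infinite equivalence relation to destroy finite generation on a normal crossing surface. Computations are encoded by convex bodies in~\cite[\S6]{HS}, for a problem on mixed volumes.

Our values of $n$ are very large, and we do not estimate them. We also do not obtain a classification for the pseudoeffective cone, because Lemma~\ref{lem:apex} needs an upper bound on an order of vanishing, and this comes from movability.

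\paragraph{Sketch of the construction}
A polynomial $P$ lies in $\cN_{r,d}$ exactly when it belongs to a compact convex set $Q$ of polynomials that is stable under suitably rescaled shifts and on which the constant coefficient is nonnegative. We regard $Q$ as a Newton polytope. In Section~\ref{sec:glue} we build a reducible subvariety $W$ of an affine space $\A$. Stability of $Q$ says that certain toric divisors on the components of $W$ agree on their intersections, and they then extend to a nef divisor on a model of $\A$. A rational map $\overline M_{0,n}\dashrightarrow\A$, constructed in Section~\ref{sec:boundary}, turns it into a class in the movable cone, which can be made linear in $P$. Conversely, if this class is a limit of movable classes, then orders of vanishing are constant along the rulings of $W$. Following the rulings from one component to the next gives the inequality $P(a)\geq0$ for every $a\in\N^r$.

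\section{Valuations on affine space are induced by divisors on \texorpdfstring{$\overline M_{0,n}$}{the moduli space}}\label{sec:boundary}

By a \emph{valuation} of a function field over $\C$ we mean the trivial valuation or a positive multiple of the order along a prime divisor on some normal model. The restriction of a valuation to a subfield is again of this kind. We identify prime divisors with their valuations.

\paragraph{Substitutions and tests.}
Substituting algebraically independent elements of $\C(t,c_1,c_2,\ldots)$ for the coordinates of an affine space and taking $\ord_t$ defines a valuation. We will use repeatedly that it does not change if $t$ is multiplied by a new indeterminate, or if the $c_i$ are replaced by power series in $t$ with algebraically independent constant terms.

Let $\A$ be an affine space with coordinates $\xi_i$ and function field $K$. Let $\alpha$ be a point of $\A$ whose coordinates are Laurent polynomials in $t,c_1,c_2,\ldots$ with integer coefficients. For an integer $R\geq1$ and a vector $u$ of new indeterminates, put
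\begin{equation}\label{eq:test}
v_{\alpha,R}(f)=\ord_t f(\alpha+t^Ru)=\min_\beta\bigl(\ord_t(\partial^\beta f)(\alpha)+R|\beta|\bigr),\qquad f\in\C[\xi].
\end{equation}
A nontrivial valuation of this form is called a \emph{test}.

\paragraph{Order functions.}
Fix a nonprincipal ultrafilter on $\N$. All limits in the index $q$, and the symbol $o(m_q)$, refer to it. Let $L$ be a function field. Consider integers $m_q\to\infty$ and nonzero subspaces $V_q\subset H^0(m_qH)\subset L$, where $H$ is a fixed divisor on a smooth projective model. Write $v(V_q)$ for the minimum of $v$ on $V_q$. We call
$$
\nu(v)=\lim_q v(V_q)/m_q
$$
an \emph{order function} of $L$. The notion does not depend on the model.

\begin{lemma}\label{lem:descent}
Let $L=F(z_1,\ldots,z_s)$ be purely transcendental over a function field $F$. Let $\nu$ be an order function of $L$ that is nonnegative on all prime divisors of $(\PP^1_F)^s$. Then there is an order function $\nu'$ of $F$ with $\nu(v)=\nu'(v|_F)$ for all valuations $v$ of $L$.
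\end{lemma}

\begin{proof}
On $(\PP^1_F)^s$ the poles of $V_q$ lie on a fixed divisor and have order $o(m_q)$. So there are $0\neq g\in F[z]$ and $e_q=o(m_q)$ such that $g^{e_q}V_q$ consists of polynomials in $z$ of degree $o(m_q)$. Let $V'_q\subset F$ be spanned by their coefficients. If $B$ is a prime divisor on a smooth projective model of $F$, then $\ord_B(V'_q)$ is the order of $g^{e_q}V_q$ along $B\times(\PP^1)^s$. Hence the $V'_q$ define an order function $\nu'$. It remains to find, for each $v$, a constant $C$ such that
\begin{equation}\label{eq:izumi}
\bigl|v(f)-\min_\beta v(f_\beta)\bigr|\leq C\deg f\qquad\text{for all } 0\ne f=\textstyle\sum f_\beta z^\beta\in F[z].
\end{equation}
By induction we may take $s=1$. The inequality is clear if $v$ is trivial on $F$. Otherwise the residue field of $v$ is transcendental over that of $v|_F$, by counting transcendence degrees. Extend $v$ to $\overline F(z)$. The numbers $v(z-a)$, $a\in\overline F$, are bounded above, since otherwise $\overline F$ would be dense in $\overline F(z)$ and the residue extension would be algebraic. Thus $v(z-a)-\min(0,v(a))$ is bounded, which is \eqref{eq:izumi} in degree one. Both terms on the left of \eqref{eq:izumi} are additive on products, by Gauss's lemma. Factoring $f$ over $\overline F$ finishes the proof.
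\end{proof}

\begin{theorem}\label{thm:boundary}
Let $v_1,\ldots,v_l$ be tests. For all large $n$ there are a dominant rational map $X=\overline M_{0,n}\dashrightarrow\A$, prime divisors $E_i\subset X$ and numbers $a_i>0$ with $v_i=a_i\ord_{E_i}|_K$, such that the following holds. Let $D$ be an $\R$-divisor on $X$, supported on the poles of the coordinates $\xi$, whose class lies in $\Mov(X)$. Then there are $m_q\to\infty$ and nonzero $f_q\in\C[\xi]$ of degree $O(m_q)$ with
$$
\lim_q v_i(f_q)/m_q=-a_i\mult_{E_i}D\qquad(1\leq i\leq l).
$$
\end{theorem}

\begin{proof}
Consider pairs of a function field and a set of its valuations, taken up to scaling. Say that $(L,\mathcal S')$ \emph{covers} $(F,\mathcal S)$ if every member of $\mathcal S$ is the restriction of a member of $\mathcal S'$, and if $L$ is the function field of some $(\PP^1_F)^s$ all of whose prime divisors lie in $\mathcal S'$. Let $\mathcal S_0$ consist of the $v_i$ and the prime divisors of $\A$. We connect $(K,\mathcal S_0)$ to the prime divisors of $\overline M_{0,n}$ by four covers. Each intermediate set consists of the prime divisors of the torus in the new coordinates and of finitely many further valuations, which we specify. The letters $u,u'$ denote new indeterminates, different for each coordinate.

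\emph{Sums.} Put $\xi_i=\sum_{j=1}^b(y_{ij}-y'_{ij})$ with $b$ large. We allow substitutions in which each new coordinate has the form
\begin{equation}\label{eq:typeM}
(\text{Laurent monomial in }t,c_1,c_2,\ldots)\cdot(1+ut^e),\qquad e\geq0.
\end{equation}
In a test, each $\xi_i$ is a difference of two sums of monomials. Assign these monomials to the $y_{ij}$ and $y'_{ij}$, assign a high power of $t$ to the unused coordinates, and take $e$ large. This changes the vector $u$ of \eqref{eq:test} by $O(t)$, so it lifts the test. The kernel of our linear map has a basis of vectors with entries $0$ and $1$, each involving one $y_{ij}$ and one $y'_{ij'}$. Take dual linear coordinates on the fibres. The divisor at infinity belonging to a basis vector is given by $t^{-1}(1+ut)$ in the two coordinates involved and by $1+u$ in the others. These divisors and the coordinate hyperplanes are of the form \eqref{eq:typeM}, and all other divisors of the generic fibre meet the torus.

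\emph{Products.} Rename the coordinates $y_a$. Make the variables $t,c_1,c_2,\ldots$ of the finitely many substitutions \eqref{eq:typeM} disjoint, and introduce a coordinate $w_c$ for each such variable $c$. Let $\beta_{ac}$ be its exponent in the monomial assigned to $y_a$, and put $y_a=w_a\prod_c w_c^{\beta_{ac}}$. We allow substitutions in which each new coordinate is
\begin{equation}\label{eq:typeE}
ut^e\quad(e\in\Z)\qquad\text{or}\qquad 1+ut^e\quad(e>0).
\end{equation}
To lift a given substitution \eqref{eq:typeM}, let $w_a$ be its factor $1+ut^e$. For its own variables put $w_t=ut$ and $w_{c_i}=c_i$. Set all other $w_c$ equal to $1+ut^{e'}$ with $e'$ large. The $w_c$ are coordinates on the fibres, and the divisors $w_c=0,\infty$ of the generic fibre are monomial valuations.

\emph{Ratios.} Write each coordinate as $w=(z-1)/(z'-1)$. The substitutions \eqref{eq:typeE} lift to monomial ones: for $ut^e$ take $(z,z')=(u,u't^{-e})$ if $e\geq0$ and $(ut^e,u')$ if $e<0$, and for $1+ut^e$ take $(ut^e,u't^e)$. Use the $z'$ as coordinates on the fibres. The divisors of the generic fibre that are not divisors of the torus are $z=0$, $z'=0$, $z'=\infty$ and $z'=1$. The first three are monomial. The last is given by $(z,z')=(1+ut,1+u't)$ for one pair, with all other coordinates generic.

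\emph{Marked points.} Write each coordinate as a quotient $\prod_{j=1}^{b'}p_j/p'_j$, using separate variables for different coordinates and with $b'$ large. Regard these $n-3$ variables as marked points on $\PP^1$, the remaining marks being $0,1,\infty$. For a nonempty set $I$ of variables, the substitutions $p=ut$, $p=u/t$ and $p=1+ut$ for all $p\in I$, with the other variables generic, are the orders along three boundary divisors. Those of the first kind restrict to all monomial valuations with weights of absolute value at most $b'$. Those of the third kind give the nonmonomial valuations of the previous step. Our homomorphism of tori splits, and the cocharacter lattice of its kernel has a basis of vectors with entries $0$ and $1$. In the dual coordinates, the divisors at $0$ and $\infty$ of the generic fibre are boundary divisors of the first two kinds. Finally, every prime divisor of the torus is a prime divisor of $\overline M_{0,n}$.

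In all four steps, the prime divisors of the lower torus or affine space lift to prime divisors of the upper torus. So each step is a cover. Forgetting a marked point is also a cover, so $n$ may be increased. This gives the map and the $E_i$.

Now let $D$ be as in the statement. Approximate it by $\Q$-divisors $D_q$ with a common finite support and with classes in the interior of $\Mov(X)$. Choose $m_q\to\infty$ such that $|m_qD_q|$ has no fixed component. The spaces $H^0(X,m_qD_q)$ define an order function with $\nu(\ord_E)=-\mult_ED$ for every prime $E\subset X$. In each cover, the divisors of the generic fibre are restrictions of primes of $X$ that are trivial on $K$, and $\nu$ vanishes on these. By Lemma~\ref{lem:descent}, applied to one cover after the other, $\nu$ descends to $K$. There it vanishes on all prime divisors of $\A$. After multiplication by a fixed polynomial to the power $o(m_q)$, the defining subspaces consist of polynomials of degree $O(m_q)$. Take for $f_q$ a general element.
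\end{proof}

\section{Convex bodies define nef divisors along a reducible variety}\label{sec:glue}

Fix $r,d$ and write $\cN=\cN_{r,d}$. Identify the polynomials of degree at most $d$ with $\R^p$ through their coefficients. The cone $\cN$ is closed and pointed, and it contains the positive orthant. Let $\ell\in\Z^p$ be given by $\langle\ell,P\rangle=P(0)$. Let $S_j$ be the operator that adds $1$ to the $j$-th variable. Its matrix has entries in $\N$, and for $a\in\N^r$ we have
\begin{equation}\label{eq:shift}
P(a)=\langle\ell,S^aP\rangle,\qquad S^a=S_1^{a_1}\cdots S_r^{a_r}.
\end{equation}
Fix an integer $e>0$ such that each $A_j=S_j/e$ has norm at most $1/2$ for the maximum norm on $\R^p$. A pair $(Q,P)$ is \emph{admissible} if $Q\subset[-1,1]^p$ is compact and convex, $P\in Q$, and $A_jQ\subset Q$ for all $j$. We then put $Q_0=\{P\}$ and $Q_j=A_jQ$. For any compact set $Q$ we write $h_Q(w)=\min_{P'\in Q}\langle w,P'\rangle$.

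\paragraph{The variety $W$.}
Let $T=\mathbb G_m^p$. For an integer matrix $B$, let $y\mapsto y^B$ be the endomorphism of $T$ that acts by $B$ on cocharacters. On $U=T\times\A^1\times\{0,\ldots,r\}$ consider the relations
\begin{equation}\label{eq:relations}
\begin{aligned}
(y,s,j)&\sim(y,s,j), &\qquad (y,s,j)&\sim(y,2s,j),\\
(y,1,j)&\sim(y,1,0), &\qquad (y^e,0,j)&\sim(y^{S_j^{\mathsf T}},1,0),
\end{aligned}
\end{equation}
where $j\geq1$ in the last one. Their parameters form a disjoint union $Z$ of copies of $T\times\A^1$ and $T$. The left and right sides are two morphisms $\pi_1,\pi_2:Z\to U$. Choose a closed embedding $Z\subset\A^b$ over $\Q$, and write $z$ for the coordinates of $\A^b$. The graphs of $\pi_1$ and $\pi_2$ are closed copies of $Z$ in $U\times\A^b$.

Let $W$ be obtained by gluing two copies of $U\times\A^b$, identifying the first graph in the first copy with the second graph in the second copy. Its coordinate ring over $\Q$ consists of the pairs of functions that agree on $Z$. This ring is finitely generated by the Artin-Tate lemma, and it surjects onto the coordinate ring of each copy. Choosing generators with integer coefficients, we embed $W$ in an affine space $\A$. The irreducible components of $W$ are
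$$
W_\iota\simeq T\times\A^1\times\A^b,\qquad \iota=(i,j)\in\{1,2\}\times\{0,\ldots,r\}.
$$
For each $\iota$, extend the functions $y_1,\ldots,y_p,s$ on $W_\iota$ to polynomials on $\A$. We denote these by $y^\iota=(y_1^\iota,\ldots,y^\iota_p)$ and $s^\iota$.

\paragraph{Valuations close to $W$.}
Let $X$ be a smooth projective variety with a dominant rational map to $\A$. For a valuation $v$ of $\C(X)$, put
$$
\rho(v)=\max\bigl(0,-v(\xi_1),-v(\xi_2),\ldots\bigr),
$$
and let $\delta_\iota(v)$ be the minimum of $v$ on a fixed set of generators of the ideal of $W_\iota$. We say that $v$ is \emph{$N$-close} to $W_\iota$ if $\delta_\iota(v)>N\rho(v)$. For an admissible pair and $\iota=(i,j)$, define
\begin{equation}\label{eq:theta}
\theta_\iota(v)=\min\bigl(h_{Q_j}(v(y^\iota)),\ v(s^\iota)+h_Q(v(y^\iota))\bigr).
\end{equation}

\begin{lemma}\label{lem:close}
There are positive integers $M,N_0$, independent of $X$ and of the admissible pair, with the following properties. If $v$ is $N_0$-close to $W_\iota$, then $|\theta_\iota(v)|\leq M\rho(v)$. If $v$ is also $N_0$-close to $W_{\iota'}$, then $\theta_\iota(v)=\theta_{\iota'}(v)$.
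\end{lemma}

\begin{proof}
Every polynomial $g$ satisfies $v(g)\geq-\rho(v)\deg g$. If $g$ vanishes on $W_\iota\cap W_{\iota'}$, then a power of $g$ lies in the sum of the two ideals. Hence, for any given $N_1$, closeness to both components with $N_0$ large implies $v(g)>N_1\rho(v)$.

Apply this with $\iota=\iota'$ to $y_k^\iota y_k^*-1$, where the polynomial $y_k^*$ extends $1/y_k$. We get $v(y_k^\iota)=-v(y_k^*)$, so $|v(y^\iota_k)|\leq C\rho(v)$ for a constant $C$. This gives the first assertion. It also shows that, for $N_1$ large,
\begin{equation}\label{eq:cases}
\theta_\iota(v)=h_{Q_j}(v(y^\iota))\ \text{ if } v(s^\iota)>N_1\rho(v),\qquad
\theta_\iota(v)=h_Q(v(y^\iota))\ \text{ if } v(s^\iota)=0.
\end{equation}
The second formula uses $Q_j\subset Q$.

Now let $\iota\neq\iota'$. The choice $g=1$ shows that the two components meet. So they lie in different copies, say the first and the second, and they meet in a union of components of $Z$. Write $y,s$ and $y',s'$ for their polynomials. According to the relation in \eqref{eq:relations}, one of the lists
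$$
(y-y',\,s-s'),\quad(y-y',\,2s-s'),\quad(y-y',\,s-1,\,s'-1),\quad(y^{S_j^{\mathsf T}}-y'^e,\,s,\,s'-1)
$$
vanishes on each of these components of $Z$. Apply the first paragraph to the products of one polynomial from each list that occurs. For $N_0$ large we find a list all of whose members have value greater than $N_1\rho(v)$. Take $N_1$ large compared with $C$.

For the first two lists, $j=j'$ and $v(y)=v(y')$, and the numbers $v(s),v(s')$ are equal or both exceed $N_1\rho(v)$. For the third, $v(y)=v(y')$ and $v(s)=v(s')=0$. For the fourth, $v(y')=A_j^{\mathsf T}v(y)$, and \eqref{eq:cases} gives
$$
\theta_\iota(v)=h_{A_jQ}(v(y))=h_Q(v(y'))=\theta_{\iota'}(v).
$$
The equality in the other cases follows directly from \eqref{eq:theta} and \eqref{eq:cases}.
\end{proof}

\paragraph{The nef divisor.}
Put $N_2=N_0+2M$ and $N_3=2(r+1)N_2+M$. For a rational number $N\geq N_3$, define
\begin{equation}\label{eq:Phi}
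\psi=\sum_\iota\delta_\iota-N\rho,\qquad
\Phi(v)=\begin{cases}\min(\psi(v),\theta_\iota(v))&\text{if $v$ is $N_2$-close to }W_\iota,\\ \psi(v)&\text{if $v$ is $N_2$-close to no component.}\end{cases}
\end{equation}
By Lemma~\ref{lem:close} this is well defined, and $\Phi(v)=0$ whenever $\rho(v)=0$. Let $\mathcal E$ be the finite set of primes of $X$ along which some coordinate $\xi_i$ has a pole.

\begin{theorem}\label{thm:nef}
For every admissible pair, the class of $D_{Q,P}=-\sum_{E\in\mathcal E}\Phi(\ord_E)\,E$ lies in $\Mov(X)$.
\end{theorem}

\begin{proof}
Suppose first that $Q$ is a rational polytope and $P$ is rational. Call a function of $v$ a \emph{model function} if it is built from finitely many functions $v\mapsto v(f)$ by rational linear combinations, minima and maxima. On every sufficiently high smooth model $X'\to X$, a model function $\phi$ has the form $\phi(v)=-v(D_\phi)$ for a $\Q$-divisor $D_\phi$. If $\phi$ is a minimum of rational linear combinations, then $D_\phi$ is semiample. Hence $D_\psi$ and the $D_{\theta_\iota}$ are nef.

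We claim that
$$
\Phi=\min\bigl(\psi,\min_\iota\lambda_\iota\bigr),\qquad \lambda_\iota=\max\bigl(\theta_\iota,\ (N_0+M)\rho-\delta_\iota\bigr).
$$
If $v$ is not $N_0$-close to $W_\iota$, then $\lambda_\iota\geq M\rho$. If it is $N_0$-close, then $\lambda_\iota\geq\theta_\iota\geq-M\rho$, and if it is $N_2$-close, then $\lambda_\iota=\theta_\iota$. With Lemma~\ref{lem:close}, this proves the claim in the first case of \eqref{eq:Phi}. In the second case $\psi\leq-M\rho$, and the claim follows as well. Thus $\Phi$ is a model function.

Choose $X'$ so that all functions involved, including $\max(0,\delta_\iota-N_2\rho)$, are given by divisors, supported on one simple normal crossings divisor. Then $G=D_\Phi-D_\psi$ is effective, and there are effective divisors $F_\iota$ such that $v$ is $N_2$-close to $W_\iota$ exactly when $v(F_\iota)>0$. By \eqref{eq:Phi}, the support of $G$ lies in the union of the $F_\iota$.

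Let $\Gamma\subset X'$ be an irreducible curve. If it is not contained in $G$, then $D_\Phi\cdot\Gamma\geq D_\psi\cdot\Gamma\geq0$. Otherwise $\Gamma\subset G\cap F_\iota$ for some $\iota$. Every valuation centred at a point of $\Gamma$ is then $N_2$-close to $W_\iota$ and has $\Phi<\psi$, so it has $\Phi=\theta_\iota$. Testing with monomial valuations shows that no component of $D_\Phi-D_{\theta_\iota}$ meets $\Gamma$. Hence $D_\Phi\cdot\Gamma=D_{\theta_\iota}\cdot\Gamma\geq0$. So $D_\Phi$ is nef. Its pushforward $D_{Q,P}$ is a limit of pushforwards of ample divisors, and these are movable.

For a general admissible pair, take a finite rational set $\Sigma\subset[-1,1]^p$ within Hausdorff distance $\varepsilon\in\Q\cap(0,1)$ of $Q$. Let $Q'$ be the convex hull of $[-\varepsilon,\varepsilon]^p$ and the sets $A^a\Sigma$, $a\in\N^r$. All but finitely many of these lie in the small cube, so $Q'$ is a rational polytope. It is stable under the $A_j$. It is within $\varepsilon$ of $Q$, because $0\in Q$. Choose $P'\in\Sigma$ within $\varepsilon$ of $P$. Then $D_{Q',P'}$ tends to $D_{Q,P}$ as $\varepsilon\to0$.
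\end{proof}

\section{A linear family of divisors on \texorpdfstring{$\overline M_{0,n}$}{the moduli space}}\label{sec:linear}

\paragraph{The tests.}
Write $t^w=(t^{w_1},\ldots,t^{w_p})$ for $w\in\Z^p$, and let $c,c',c''$ be indeterminates or vectors of indeterminates. Consider the following points $\alpha=(y,s,z)$ of $W$, each with a linear function of $P\in\R^p$ that we call its \emph{value}:
$$
\begin{array}{llll}
\text{(a)}&(c,\ c',\ c''/t)&\text{on each }W_\iota,&\text{value }0;\\[2pt]
\text{(b)}&(t^\ell,\ 1,\ 0)&\text{on }W_{(1,0)},&\text{value }0;\\[2pt]
\text{(c)}&(ct^w,\ 0,\ 0)&\text{on }W_{(1,0)},&\text{value }\langle w,P\rangle.
\end{array}
$$
In (c), the vector $w$ runs through $0$, the standard basis vectors and their negatives. These points define tests $v=v_{\alpha,R}$. As $R$ grows, $\rho(v)$ stays constant and $\delta_\iota(v)$ tends to infinity for the component on which $\alpha$ was chosen. Fix $R$ so large that each test satisfies the following: it is $N_2$-close to that component, $\psi(v)>0$ for all $N\leq N_3+1$, and $v(y^\iota)=\ord_t y(\alpha)$. We also require $v(s^\iota)=0$ in (a), (b) and $v(s^\iota)>0$ in (c).

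From now on, $X=\overline M_{0,n}\dashrightarrow\A$ is the map that Theorem~\ref{thm:boundary} provides for these tests $v_i$.

\begin{lemma}\label{lem:linear}
There is a rational linear map $P\mapsto D(P)$ from $\R^p$ to the $\R$-divisors supported on $\mathcal E$ such that $D(P)\in\Mov(X)$ for $P\in\cN$, and such that $-a_i\mult_{E_i}D(P)$ is the value of $v_i$ for every $i$ and every $P\in\R^p$.
\end{lemma}

\begin{proof}
Since $\rho>0$ on $\mathcal E$, we can choose $N\in[N_3,N_3+1]$ with $\psi(\ord_E)\neq0$ for all $E\in\mathcal E$. Let $\Omega$ be the finite set of vectors $w=\ord_E(y^\iota)$ and $A_j^{\mathsf T}w$, for all $E\in\mathcal E$ and all $\iota,j$.

The cone $\cN$ has nonempty interior. So for each $w\in\Omega$ that is negative somewhere on $\cN$, there is a rational $P_w\in\cN$ with $\langle w,P_w\rangle<0$. Let $Q^0\subset\cN$ be the closed convex hull of $0$ and all $A^aP_w$. These points accumulate only at $0$, so $h_{Q^0}$ takes rational values on $\Omega$. Taking the $P_w$ small, we have $Q^0\subset[-1,1]^p$, and for every $w\in\Omega$
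\begin{equation}\label{eq:alternative}
-1<h_{Q^0}(w)<0,\qquad\text{or}\qquad h_{Q^0}(w)=0\ \text{ and }\ w\geq0\text{ on }\cN.
\end{equation}

Let $P\in\cN$ be small, and let $Q$ be the closed convex hull of $Q^0$ and all $A^aP$. Then $(Q,P)$ is admissible, and $h_Q=h_{Q^0}$ on $\Omega$ by \eqref{eq:alternative}. For $E\in\mathcal E$, formulas \eqref{eq:theta} and \eqref{eq:Phi} show that $\Phi(\ord_E)$ is a rational constant, unless $E$ is $N_2$-close to a component $W_\iota$ with $j=0$. In that case, with $w=\ord_E(y^\iota)$,
$$
\Phi(\ord_E)=\min(b_E,\langle w,P\rangle),\qquad b_E=\min\bigl(\psi(\ord_E),\ \ord_E(s^\iota)+h_{Q^0}(w)\bigr).
$$
For small $P$ this equals $\langle w,P\rangle$ if $b_E>0$, and $b_E$ if $b_E<0$. If $b_E=0$, then $h_{Q^0}(w)$ is an integer. By \eqref{eq:alternative} we get $\langle w,P\rangle\geq0$, so the minimum is $0$.

Thus each coefficient of $D_{Q,P}$ is a rational constant or a rational linear function of the small element $P\in\cN$. Choose a rational linear form $\lambda$, positive on $\cN\setminus\{0\}$ and so large that all $P\in\cN$ with $\lambda(P)=1$ are small. Multiplying the constant coefficients by $\lambda(P)$ defines $D(P)$. It lies in $\Mov(X)$ for $P\in\cN$ by Theorem~\ref{thm:nef}.

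For the tests (a) and (b), $w$ is zero or a positive multiple of $\ell$. Then $h_{Q^0}(w)=0$ and the constant is $0$. For (c) we have $\ord_E(s^\iota)\geq1$, so $b_E>0$. If a test has $\rho=0$, both its value and its coefficient are zero. This proves the last assertion.
\end{proof}

\section{Movability forces nonnegativity}\label{sec:converse}

Let $P\in\R^p$, and assume that $D(P)\in\Mov(X)$. Theorem~\ref{thm:boundary} and Lemma~\ref{lem:linear} give polynomials $f_q$ of degree $O(m_q)$ such that, for every test $v_i$, the ratio $v_i(f_q)/m_q$ tends to the value of $v_i$.

\paragraph{Orders along arcs.}
An \emph{arc} is a point with coordinates in $\Bbbk((t))$, for some field $\Bbbk\supset\C$. The polynomials $f_q$ may vanish on $W$, so we also keep track of their derivatives of low order. For an arc $\alpha$ of $\A$ and $\varepsilon>0$, put
$$
\omega_\varepsilon(\alpha)=\lim_q\frac1{m_q}\min_{|\beta|\leq\varepsilon m_q}\ord_t(\partial^\beta f_q)(\alpha),\qquad
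\omega(\alpha)=\lim_{\varepsilon\to0}\omega_\varepsilon(\alpha)\in(-\infty,\infty].
$$
The second limit is increasing as $\varepsilon$ decreases. Replacing $t$ by $t^e$ multiplies $\omega$ by $e$.

We need one consequence of Taylor's formula. Let $\alpha(\tau)=\sum_\gamma\alpha_\gamma\tau^\gamma$ be a formal family of arcs with $\ord_t\alpha_\gamma\geq-C$ for all $\gamma$, where $C\geq0$. For a polynomial $g$, the coefficient $g_\gamma$ of $\tau^\gamma$ in $g(\alpha(\tau))$ satisfies
\begin{equation}\label{eq:taylor}
\ord_t g_\gamma\geq\min_{|\beta|\leq|\gamma|}\ord_t(\partial^\beta g)(\alpha(0))-C|\gamma|.
\end{equation}

\begin{lemma}\label{lem:ruling}
On the arcs of $W_\iota$, the function $\omega$ does not depend on the coordinates $z$. It induces the same function on the arcs of both copies of $U$, and this function takes equal values on arcs related by \eqref{eq:relations}.
\end{lemma}

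\begin{proof}
By test (a) and \eqref{eq:test}, the restriction of $\partial^\beta f_q$ to $W_\iota$ has degree at most $R|\beta|+o(m_q)$ in $z$. Join two arcs with the same $y,s$ by $\alpha(\tau)=(y,s,z_0+\tau(z_1-z_0))$. For $|\beta|\leq\varepsilon m_q$, the polynomial $(\partial^\beta f_q)(\alpha(\tau))$ eventually has degree at most $(R+1)\varepsilon m_q$. Its value at $\tau=1$ is the sum of its coefficients. So \eqref{eq:taylor} gives
$$
\omega_\varepsilon(\alpha(1))\geq\omega_{(R+2)\varepsilon}(\alpha(0))-C(R+1)\varepsilon.
$$
Letting $\varepsilon\to0$ and exchanging the two arcs proves the first assertion. We obtain functions $\omega^{(1)},\omega^{(2)}$ on the arcs of $U$. By the construction of $W$, they satisfy $\omega^{(1)}\circ\pi_1=\omega^{(2)}\circ\pi_2$. The first relation in \eqref{eq:relations} shows that they coincide, and the rest follows.
\end{proof}

We write $\omega(y,s,j)$ for this function on the arcs of $U$. The relation $s\sim2s$ makes the point $s=1$ behave like a generic point of the line.

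\begin{lemma}\label{lem:generic}
For all $w\in\Z^p$ and all $j$, we have $\omega(t^w,1,j)\leq\omega(t^w,0,j)$.
\end{lemma}

\begin{proof}
Let $\alpha(s)$ be the arc of $W_{(1,j)}$ with $y=t^w$, $z=0$ and the given $s$. Let $c$ be an indeterminate. Specialization gives $\omega(\alpha(c))\leq\omega(\alpha(0))$, so it suffices to show $\omega(\alpha(1))\leq\omega(\alpha(c))$.

Fix positive integers $k,l$, and let $g$ be a derivative of $f_q$ with $g(\alpha(c))\neq0$. Write $g(\alpha(s))=t^a(g_0(s)+O(t))$, where $g_0\in\C[s]$ is nonzero. Its degree is at most $C_1m_q$ for a constant $C_1$. At one of the points $2^i$, $0\leq i<k$, its multiplicity is therefore at most $C_1m_q/k$. Expanding around that point gives
$$
\ord_t g\bigl(\alpha(2^i(1+ct^l))\bigr)\leq a+lC_1m_q/k.
$$
Consequently
$$
\min_{0\leq i<k}\omega_\varepsilon\bigl(\alpha(2^i(1+ct^l))\bigr)\leq\omega_\varepsilon(\alpha(c))+lC_1/k.
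$$
As $\varepsilon\to0$, the $k$ terms on the left have the same limit, by Lemma~\ref{lem:ruling}. Letting $k\to\infty$ afterwards, we get $\omega(\alpha(1+ct^l))\leq\omega(\alpha(c))$.

There is a constant $C_2$ such that $\alpha(1+ct^l)-\alpha(1)$ has order at least $l-C_2$, and all derivatives of $f_q$ have order at least $-C_2m_q$ at $\alpha(1)$. Expand around $\alpha(1)$, and separate the terms of degree at most $\varepsilon m_q$ from the others. For $l\geq C_2$ this gives
$$
\omega(\alpha(c))\geq\omega_\varepsilon(\alpha(1+ct^l))\geq\min\bigl(\omega_{2\varepsilon}(\alpha(1)),\ \varepsilon(l-C_2)-C_2\bigr).
$$
Now let $l\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\begin{lemma}\label{lem:apex}
For all $w\in\Z^p$, we have $\omega(t^w,0,0)\leq\langle w,P\rangle$.
\end{lemma}

\begin{proof}
Identify $T$ with the subvariety $s=z=0$ of $W_{(1,0)}$. The test (c) belonging to the zero vector has value $0$. Hence some derivative of $f_q$ of order $o(m_q)$ has a nonzero restriction $g_q$ to $T$. By the other tests (c) and \eqref{eq:test}, all exponents of the Laurent polynomial $g_q$ are $m_qP+o(m_q)$. So $g_q=y^{b_q}g'_q$, where $b_q/m_q\to P$ and $g'_q$ is a polynomial of degree $o(m_q)$.

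Substitute $y_i=t^{w_i}(1+\tau_i)$. The lowest power of $t$ that occurs in $g_q$ is $m_q\langle w,P\rangle+o(m_q)$. Its coefficient is a unit of $\C[[\tau]]$ times a nonzero polynomial of degree $o(m_q)$. So this power of $t$ occurs together with some $\tau^\gamma$, where $|\gamma|=o(m_q)$. By \eqref{eq:taylor}, some derivative of $f_q$ of order $o(m_q)$ has order at most $m_q\langle w,P\rangle+o(m_q)$ at the arc $t^w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
By Lemma~\ref{lem:linear}, $D(P)\in\Mov(X)$ for $P\in\cN$. Conversely, assume $D(P)\in\Mov(X)$ and put $\mu(w)=\omega(t^w,1,0)$. Test (b) gives $\mu(\ell)\geq0$. For $j\geq1$, Lemmas~\ref{lem:ruling} and~\ref{lem:generic} give
$$
\mu(S_j^{\mathsf T}w)=\omega(t^{ew},0,j)\geq\omega(t^{ew},1,j)=\mu(ew)=e\,\mu(w).
$$
By induction, $\mu(w)\geq0$ for every vector $w=(S^a)^{\mathsf T}\ell$ with $a\in\N^r$. For such a vector, Lemmas~\ref{lem:generic} and~\ref{lem:apex} and equation \eqref{eq:shift} show that
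$$
0\leq\mu(w)\leq\omega(t^w,0,0)\leq\langle w,P\rangle=P(a).
$$
Thus $P\in\cN$. The kernel of $P\mapsto[D(P)]$ lies in $\cN\cap-\cN=\{0\}$, so the map is injective.
\end{proof}

\section{Diophantine equations and proof of the main theorem}\label{sec:main}

We use the theorem of Davis-Putnam-Robinson-Matiyasevich~\cite{Mat}: every recursively enumerable subset of $\N^m$ is the set of $a$ for which an equation $F(a,z)=0$, with $F$ an integer polynomial, has a solution $z$ in natural numbers. All recursively enumerable subsets of $\N^m$ are fibres of a single one in $\N^{m+1}$. Hence the degree of $F$ and its number of variables can be taken to depend only on $m$.

\begin{proof}[Proof of Theorem~\ref{thm}]
Sections of $\Mov(X)$ are closed pointed convex cones, and the appendix shows that they are effectively closed.

Let $C\subset\R^k$ be a pointed, effectively closed convex cone. Let $\mathcal A$ be the set of $a\in\Z^k$ that are positive on $C\setminus\{0\}$. These are the integer points in the interior of the dual cone, so
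$$
C=\{x:\langle a,x\rangle\geq0\text{ for all }a\in\mathcal A\}.
$$
After a rational change of coordinates, we may assume that $C$ lies in the nonnegative orthant. A vector $a$ belongs to $\mathcal A$ exactly when the compact set $\{\|x\|=1,\ \langle a,x\rangle\leq0\}$ is covered by finitely many of the balls that enumerate the complement of $C$. Each finite covering can be checked by Tarski's algorithm. Thus $\mathcal A$ is recursively enumerable.

Choose $F(a,a',z)$ such that, for $a,a'\in\N^k$, it has a zero $z$ in natural numbers exactly when $a-a'\in\mathcal A$. Put
$$
P_x(a,a',z)=\sum_{i=1}^k x_i\bigl(a_i-a'_i+a'_i\,F(a,a',z)^2\bigr).
$$
This polynomial is linear in $x$. Its number $r$ of variables and a bound $d$ for its degree depend only on $k$. At a zero of $F$, its value is $\langle a-a',x\rangle$. At any other point of $\N^r$, the coefficient of each $x_i$ is nonnegative. Hence $P_x\in\cN_{r,d}$ if and only if $x\in C$. The map $x\mapsto P_x$ is injective because $C$ is pointed. Theorem~\ref{thm:poly} completes the proof.
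\end{proof}

\subsection{Closed sets on a plane section of the cone}

The last part of the following corollary should be compared with the Cantor set of~\cite[Theorem~6.1]{Bra}.

\begin{corollary}
For every sufficiently large $n$, the variety $X=\overline M_{0,n}$ has the following properties.
\begin{enumerate}
\item No algorithm decides whether a given integral combination of boundary divisors lies in $\Mov(X)$.
\item Some two-dimensional section of $\Mov(X)$ has a boundary ray whose slope is not a computable real number.
\item For every effectively closed subset $\Sigma$ of the unit circle, there is a rational affine plane in $N^1(X)_\R$ that meets $\Mov(X)$ in the convex hull of $\Sigma$, in suitable rational coordinates. This plane section meets the circle exactly in $\Sigma$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $H\subset\N$ be recursively enumerable and not recursive, and let $F(a,z)$ define it. The polynomial $F(a,z)^2-1$ in $z$ is nonnegative on all tuples of natural numbers exactly when $a\notin H$. So (1) follows from Theorem~\ref{thm:poly}.

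The number $\eta=\sum_{a\in H}4^{-a-1}$ is not computable, but it is the limit of a computable increasing sequence. Therefore the cone spanned by $(1,\eta)$ and $(1,1)$ is effectively closed, which gives (2).

By compactness, the rational open half-planes containing $\Sigma$ are recursively enumerable. The opposite open half-planes cover the complement of its convex hull. Hence the cone over this convex hull is effectively closed, and Theorem~\ref{thm} with $k=3$ gives (3).
\end{proof}

\section{Appendix: movable cones are effectively closed}

Let $X$ be any smooth complex projective variety, let $H$ be very ample, and put $B=K_X+(\dim X+2)H$. We claim that an integral divisor $D$ lies in $\Mov(X)$ if and only if $|mD+B|$ is nonempty and has no fixed component for every $m\geq1$.

The condition is clearly sufficient. If $D\in\Mov(X)$, then $mD+H$ lies in the interior of $\Mov(X)$. It is therefore big, and its asymptotic multiplier ideal $\mathcal J$ is trivial in codimension one. By Nadel vanishing and Castelnuovo-Mumford regularity, $\mathcal O_X(mD+B)\otimes\mathcal J$ is globally generated~\cite[Corollary~11.2.13]{Laz}. This proves the claim.

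The variety $X$, the divisor $B$ and a basis of $N^1(X)_\Q$ consisting of ample divisors are defined over a finitely generated field. Over this field the condition is decidable for each $D$ and $m$. So the rational classes outside $\Mov(X)$ are recursively enumerable. Let $O$ be the open cone spanned by the ample basis. Since $\Mov(X)$ is closed and stable under addition of $O$, its complement is the union of the open sets $D-O$, where $D$ runs through these rational classes. The preimage of each such set under a rational linear map is an explicit open rational polyhedron. Hence every section of $\Mov(X)$ is effectively closed.

\end{document}
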